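\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\ssm{\smallsetminus}

\begin{document}

\title[Mapping tori of hyperbolic groups]{Isoperimetric inequalities for mapping tori of endomorphisms of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping torus of an injective endomorphism of a hyperbolic group satisfies a quadratic isoperimetric inequality unless it contains $BS(1,q)$ for some $q\ge2$, in which case its Dehn function is exponential. In particular, every hyperbolic-by-cyclic group satisfies a quadratic isoperimetric inequality.
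\end{abstract}

\maketitle

An injective endomorphism $\phi$ of a group $H$ has a {\em mapping torus}
$$H\ast_\phi=\langle H,t\mid t^{-1}ht=\phi(h),\ h\in H\rangle ,$$
which is the semidirect product $H\rtimes_\phi\Z$ when $\phi$ is onto. Our aim is to determine the Dehn functions of these groups when $H$ is hyperbolic in the sense of Gromov.

Most of what is known concerns free groups. Macura \cite{Ma} obtained a quadratic isoperimetric inequality for mapping tori of polynomially growing automorphisms. Bridson and Groves did so for positive automorphisms \cite{BG1}, and then for all automorphisms \cite{BG2}. Mutanguha \cite{Mu} developed a structure theory for non-surjective endomorphisms, and the statement that mapping tori of free groups have linear, quadratic or exponential Dehn function appears in work of Linton \cite[Section 8]{Li}. Beyond free groups, Sun \cite{Su} established the quadratic inequality for automorphisms of hyperbolic groups that are one-ended and torsion-free, and asked whether it holds for automorphisms of all hyperbolic groups \cite[Question 1.1]{Su}. We shall answer this question and treat endomorphisms at the same time.

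Recall that $BS(1,q)=\langle z,s\mid s^{-1}zs=z^q\rangle$.

\begin{mainthm}
Let $\phi$ be an injective endomorphism of a hyperbolic group $H$. If $H\ast_\phi$ contains no subgroup $BS(1,q)$ with $q\ge2$, then it satisfies a quadratic isoperimetric inequality. Otherwise its Dehn function is exponential.
\end{mainthm}

The second alternative does not occur for automorphisms.

\begin{maincor}
For every hyperbolic group $H$ and every automorphism $\phi$ of $H$, the group $H\rtimes_\phi\Z$ satisfies a quadratic isoperimetric inequality.
\end{maincor}

Here $H$ may have infinitely many ends and may have torsion. One cannot expect to remove the torsion by passing to finite index: by \cite{KW}, the non-residually finite hyperbolic group announced in \cite{OAI} gives rise to hyperbolic groups that are not virtually torsion-free. Our proof uses none of the isoperimetric theorems quoted above, so it also gives another proof of the Bridson--Groves theorem.

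For torsion-free $H$, Dahmani and Krishna \cite{DK} showed that $H\rtimes_\phi\Z$ is hyperbolic relative to the mapping tori of polynomially growing subgroups; see also \cite{DL}, \cite{Gh}. It is these peripheral subgroups that cause the difficulty. They need not be non-positively curved \cite{Ge}. They can be cut into simpler pieces along cyclic subgroups, as in Macura's work, but a loop of length $n$ may then fall into about $n$ loops, each of length about $n$. A quadratic inequality in the pieces therefore gives, on the face of it, only a cubic bound.

We get round this by carrying a stronger estimate through the induction. This {\em strip inequality} says that a loop consisting mostly of two periodic paths transverse to the fibres has small area. The central result of the paper is that the strip inequality passes from vertex stabilisers to the whole group for a class of actions on fine hyperbolic graphs in which edge stabilisers may be infinite. The rest of the proof consists of finding enough such actions.

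The paper is arranged as follows. Section \ref{s:strips} introduces the strip inequality and disposes of the exponential case. The Combination Theorem is proved in Section \ref{s:comb}. In Section \ref{s:strategy} we state a sharper form of the Main Theorem and set up an induction over splittings with finite edge groups. Section \ref{s:one} deals with one-ended groups, Section \ref{s:tt} with automorphisms of groups with infinitely many ends, and Sections \ref{s:cond} and \ref{s:corr} with non-surjective endomorphisms. The induction is completed in Section \ref{s:proof}, which is followed by a glossary of constants.

\section{Lines, Strips and Stretched Elements}\label{s:strips}

\subsection{Area}
A {\em model} for a finitely generated group $G$ is a connected graph $X$ on which $G$ acts freely and cocompactly. The group is finitely presented if and only if, for some $R$, one obtains a simply connected complex by attaching a 2-cell along each loop of length at most $R$. With such an $R$ fixed, the {\em area} of a loop is the least number of 2-cells in a van Kampen diagram for it. See \cite{BH} for background on Dehn functions and hyperbolic groups.

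The constants implicit in the notation $O(\cdot)$ may depend on the groups, actions and maps that have been fixed, but not on the loop or path being estimated.

\subsection{The strip inequality}
Let $\chi:G\to\Z$ be a homomorphism, possibly zero. Assign an integer {\em time} to each vertex of $X$, in such a way that each $g\in G$ increases time by $\chi(g)$. If $\chi(g)\ne0$ and $\rho$ is an edge-path from a vertex $x$ to $gx$, we call the concatenation of the paths $g^i\rho$, $i\in\Z$, a {\em line} with {\em period} $g$. A segment of a given line whose endpoints differ in time by $s$ has length $O(1+|s|)$.

\begin{definition}
The pair $(G,\chi)$ satisfies the {\em strip inequality} if $G$ is finitely presented and, for each finite set of $G$-orbits of lines, there is a constant $K$ with the following property. If a loop of length $n$ consists of at most two segments of these lines and at most $m$ other edges, where $m\ge1$, then its area is at most $Kmn$.
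\end{definition}

We may always assume that $m\le n$. Taking $m=n$ gives a quadratic isoperimetric inequality. Subgroups will always be equipped with the restriction of $\chi$, and only $\ker\chi$ matters.

An equivariant map between models takes lines to lines, and the cost of passing to another model and back is $O(n)$. So the strip inequality is independent of $X$ and $R$. It holds for $G$ if and only if it holds for a subgroup of finite index, since one can use the same model for both. Note also that we may exchange a line for another whose period has a non-zero power in common with its own: this costs area $O(n)$ and adds $O(1)$ to $m$.

\begin{lemma}\label{normal}
Suppose that $G$ satisfies a quadratic isoperimetric inequality. Consider two orbits of lines, with periods $a$ and $b$ raised to powers so that $\chi(a)=\chi(b)>0$. In order to obtain the bound $O(mn)$ for loops containing one segment from each orbit, it suffices to find $K_0$ such that all null-homotopic words
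$$a^{-k}xb^ky^{-1}\qquad\text{with } |x|,|y|\le m \text{ and } k\ge K_0m$$
have area $O(mk)$.
\end{lemma}

\begin{proof}
At a cost of $O(n)$ the loop becomes a word $a^ixb^jy^{-1}$ with $|x|,|y|=O(m)$. Applying $\chi$ gives $|i+j|=O(m)$, so by enlarging $x$ we may assume that $i=-j$. Exchanging the roles of $x$ and $y$ if necessary, we may assume that $j\ge0$. If $j=O(m)$, the quadratic inequality applies.
\end{proof}

\begin{lemma}\label{abelian}
Finitely generated virtually abelian groups satisfy the strip inequality, for every $\chi$.
\end{lemma}

\begin{proof}
We may assume that $G=\Z^r$. A loop with at most one segment has length $O(m)$. In the situation of Lemma \ref{normal} we have $k(b-a)=y-x$, so $a=b$ if $K_0$ is large. Commuting $a^k$ past $x$ costs $O(mk)$ and leaves a loop of length $O(m)$.
\end{proof}

\subsection{Mapping tori}
Throughout, $H$ is a hyperbolic group, $\phi$ is an injective endomorphism, $\G=H\ast_\phi$, and $\chi:\G\to\Z$ is given by $\chi(H)=0$ and $\chi(t)=1$.

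By an {\em iterate} of $\phi$ we mean a map $\psi(y)=h^{-1}\phi^p(y)h$ with $p\ge1$ and $h\in H$. This is conjugation by $s=t^ph$. If $V\le H$ and $\psi(V)\subset V$, then $\langle V,s\rangle\cong V\ast_\psi$, because every element of $V\ast_\psi$ has the form $s^ivs^{-j}$. If moreover $\psi(H)\subset V$, then $\langle V,s\rangle=\chi^{-1}(p\Z)$. In particular, we are free to replace $\phi$ by an iterate.

\begin{lemma}\label{two}
If $\psi$ is an injective endomorphism of a two-ended group $E$, then $\psi(z)=z^q$ for some $z$ of infinite order and some $q\neq0$. If $|q|=1$, then $\psi$ is onto.
\end{lemma}

\begin{proof}
The elements of infinite order generate a $\psi$-invariant subgroup $A\rtimes\langle w\rangle$ with $A$ finite, and $\psi(w)\in Aw^q$ for some $q\ne0$. Some non-trivial subgroup of $\langle w\rangle$ is central in this group, of index $d$ say. Then $\psi(w)^d=w^{qd}$, and we take $z=w^d$. If $|q|=1$, then $\langle z\rangle$ has the same index in $\psi(E)$ as in $E$.
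\end{proof}

\subsection{The exponential case}
An element $z\in H$ of infinite order is {\em stretched} if $\psi(z)=z^q$ for some iterate $\psi$ and some $q$ with $|q|\ge2$. On squaring $\psi$, we may assume that $q\ge2$. The lower bound in the next proposition is the familiar one for Baumslag--Solitar groups; compare \cite{Ka} for free $H$.

\begin{proposition}\label{exp}
The group $\G$ contains some $BS(1,q)$ with $q\ge2$ if and only if there is a stretched element. In this case $\phi$ is not onto and the Dehn function of $\G$ is exponential.
\end{proposition}

\begin{proof}
A stretched element gives the subgroup $\langle z\rangle\ast_\psi\cong BS(1,q)$. Conversely, suppose that $g^{-1}ag=a^q$ in $\G$, with $a$ of infinite order. Then $\chi(a)=0$, so we may conjugate $a$ into $H$. Writing $g=t^iht^{-j}$, we see that $\phi^i(a)$ is conjugate in $H$ to $\phi^j(a)^q$. If $i\le j$, it follows that $\phi^i(a)$ is a $q^k$-th power for every $k$, which is impossible in a hyperbolic group. So $i>j$ and $\phi^j(a)$ is stretched. If $\phi$ were onto, a stretched element would satisfy $z=\psi^{-k}(z)^{q^k}$ for all $k$, which is impossible for the same reason.

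Given a null-homotopic word of length $n$, use the relations to move each $t$ to the left and each $t^{-1}$ to the right. After exponentially many moves we reach $t^kut^{-k}$, where $u$ has at most exponential length and is trivial in $H$. This gives the upper bound.

For the lower bound we may assume that $\phi(z)=z^q$. Let $E$ be the centraliser of $z$ in $H$, let $\omega:E\to\mathbb Q$ be the homomorphism with $\omega(z)=1$, and choose $y\in E$ with $\omega(y)$ positive and minimal. If $y=\phi(y')$, then $y'\in E$ and $\omega(y)=q\,\omega(y')$. Hence $y\notin\phi(H)$. It follows that the loop
$$(t^{-k}zt^k)\,y\,(t^{-k}z^{-1}t^k)\,y^{-1}$$
crosses no edge of the Bass--Serre tree of $\G$ more than twice. Therefore, in any van Kampen diagram, a $t$-corridor joins the first and last letters of $t^{-k}zt^k$. The bottom of this corridor represents $z^{q^{k-1}}$, and $\langle z\rangle$ is undistorted in $H$, so the number of 2-cells in the corridor is exponential in $k$.
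\end{proof}

\section{The Combination Theorem}\label{s:comb}

A {\em circuit} in a simplicial graph is an embedded loop. The graph is {\em fine} if each edge lies in only finitely many circuits of each length \cite{Bo2}.

\begin{theorem}[Combination Theorem]\label{comb}
Let $\chi:G\to\Z$ be a homomorphism, and let $G$ act with finitely many orbits of edges on a connected, fine, hyperbolic graph $Z$. Suppose that:
\begin{enumerate}
\item each edge stabiliser meets $\ker\chi$ in a finite group;
\item each element of $G$ is loxodromic or has a non-zero power that fixes a vertex;
\item each vertex stabiliser satisfies the strip inequality.
\end{enumerate}
Then $G$ satisfies the strip inequality.
\end{theorem}

Condition (2) holds for every action on a tree. It also holds for the action of a relatively hyperbolic group on its coned-off Cayley graph \cite{Os}, which is fine and hyperbolic and has finite edge stabilisers. Thus we obtain an analogue of Farb's bound on Dehn functions \cite{Fa}.

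\begin{corollary}\label{relhyp}
If $G$ is hyperbolic relative to finitely many subgroups that satisfy the strip inequality, then $G$ satisfies it.
\end{corollary}

\subsection{Crossings and rails}
By (1), edge stabilisers are virtually cyclic. So Lemma \ref{abelian} allows us to subdivide $Z$ and assume that there are no inversions.

We build a model $X$ for $G$. Take an equivariant family of disjoint models $X_v$ for the vertex stabilisers $G_v$. For each orbit of edges $e=[v,w]$ of $Z$, add one free orbit of edges, a representative of which joins $X_v$ to $X_w$. We call the new edges {\em crossings}. The crossings over $e$ form a single $G_e$-orbit. Area in $X$ will be measured using a large value of $R$ that depends only on the data of this subsection and on presentations for the $G_v$. That $G$ is finitely presented will follow from Lemma \ref{elliptic}.

Since $Z$ is hyperbolic, there is $r_0$ such that each circuit of length $r$ bounds a disc diagram with $O(r)$ faces, each bounded by a circuit of length at most $r_0$. Call these circuits {\em short}. By fineness there are finitely many orbits of short circuits, and any two edges in a circuit have commensurable stabilisers.

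For each edge $e$ with infinite stabiliser, choose a central element $g_e\in G_e$. We do this equivariantly, and so that $\chi(g_e)$ is positive and independent of $e$. Replacing all of these elements by a common power, we arrange that $g_e=g_{e'}$ whenever $e$ and $e'$ lie in a short circuit. If an oriented crossing $c$ over such an edge $e$ ends at $x\in X_v$, its {\em rail} is a line in $X_v$ through $x$ with period $g_e$. We choose rails equivariantly, so they form finitely many orbits, and $c$ and $g_ec$ have the same rail.

\begin{lemma}[Lifting Circuits]\label{lift}
Let $e_1\dots e_r$ be a circuit in $Z$, or a backtrack $e\bar e$. Let $c_i$ be a crossing over $e_i$, starting at time $t_i$, and suppose that the $t_i$ lie in an interval of length $O(n)$, where $n\ge r$. Then there are paths $\eta_i$, each in a vertex space, such that $c_1\eta_1\dots c_r\eta_r$ is a loop of area $O(rn)$. Each $\eta_i$ consists of a possibly empty segment of a rail, of length $O(1+|t_i-t_{i+1}|)$, and $a_i$ further edges, where $\sum a_i=O(r)$.
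\end{lemma}

\begin{proof}
Fill the circuit with a disc as above; for a backtrack use a single bigon. Either all edges of the disc have finite stabilisers, or they all have the same element $g=g_e$.

Choose a crossing over each edge of the disc. In the finite case, use $c_i$ over $e_i$. In the infinite case, choose all of the crossings at times within $O(1)$ of $t_1$, using a translate $g^{k_i}c_i$ over $e_i$. Then $|k_i|=O(n)$ and $|k_i-k_{i+1}|=O(1+|t_i-t_{i+1}|)$.

In both cases the crossings round a face form one of finitely many configurations modulo $G$. So at each corner we can join them by a path of bounded length in the relevant vertex space, and each face lifts to a loop of bounded length. At an interior vertex of valence $d$, the corner paths form a loop of length $O(d)$ in a vertex space, and this has area $O(d^2)$. At the boundary vertex that follows $e_i$ they form a path $\alpha_i$, and $\sum|\alpha_i|=O(r)$. The boundary crossings and the $\alpha_i$ therefore form a loop of area $O(r^2)$. In the finite case we take $\eta_i=\alpha_i$.

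In the infinite case, $g$ moves every vertex of this loop a bounded distance. Translate each subpath $\alpha_i\cdot(g^{k_{i+1}}c_{i+1})$ by $g^{-k_{i+1}}$, one power of $g$ at a time, letting its endpoints run along the rails of $c_i$ and $c_{i+1}$. This sweeps out $O((1+|\alpha_i|)n)$ loops of bounded length. After cancelling along the rails we obtain the required loop: $\eta_i$ follows the rail from $c_i$ to $g^{k_i-k_{i+1}}c_i$, and then follows $g^{-k_{i+1}}\alpha_i$.
\end{proof}

\subsection{Lines in vertex spaces}

\begin{lemma}\label{elliptic}
Fix finitely many orbits of lines, each contained in a vertex space. If a loop $\gamma$ of length $n$ in $X$ consists of at most two segments of these lines and at most $m$ other edges, where $1\le m\le n$, then its area is $O(mn)$.
\end{lemma}

\begin{proof}
Call the segments and the other edges the {\em atoms} of $\gamma$. The image of $\gamma$ in $Z$ is a loop of length at most $m$. By repeatedly deleting from it a subpath that is a circuit or a backtrack, we partition the crossings of $\gamma$ into classes. Draw $\gamma$ as the boundary of a disc and join cyclically consecutive crossings of each class by chords. The chords do not cross, so the classes span polygons with disjoint interiors. Map the chords to the paths $\eta_i$ of Lemma \ref{lift}. The polygons then have total area $O(mn)$.

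Each remaining region $P$ is bounded by a loop in a single vertex space, and its sides are chords and atoms. Each side cuts off an arc of $\gamma$ from $P$; for an atom, this arc is the atom itself. These arcs partition $\gamma$. Let $n_1\ge n_2\ge\cdots$ be their lengths, with zeros appended if necessary. The endpoints of the $j$-th side differ in time by $O(\min\{n_j,n-n_j\})$. So this side consists of a segment of a line, of length $O(1+\min\{n_j,n-n_j\})$, and some extra edges. Let $a(P)$ be the number of sides of $P$ plus the number of extra edges. Lemma \ref{lift} gives $\sum_Pa(P)=O(m)$.

The perimeter of $P$ is $O(n-n_1+a(P))$, and only $O(n-n_1-n_2+a(P))$ of its edges lie outside the segments belonging to the first two sides. By hypothesis (3), the area of $P$ is
$$O\big((n-n_1)(n-n_1-n_2)+n\,a(P)\big).$$

To sum the first term, say that $P$ {\em separates} an ordered triple of edges of $\gamma$ if they lie in three different arcs of $P$. Choosing the edges one at a time, we see that $P$ separates at least $n(n-n_1)(n-n_1-n_2)$ triples. No triple is separated by two regions $P\neq P'$, because all but one of the arcs of $P'$ lie in a single arc of $P$. Moreover, a separated triple meets three atoms, and hence contains one of the $m$ edges outside the two segments. There are at most $3mn^2$ such triples. Thus
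$$\sum_P(n-n_1)(n-n_1-n_2)\le 3mn,$$
and the lemma follows.
\end{proof}

In particular, $G$ is finitely presented and satisfies a quadratic isoperimetric inequality.

\subsection{Loxodromic lines}
We need a version of the standard acylindricity property of fine graphs (cf.\ \cite{Bo2}, \cite{Os}).

\begin{lemma}\label{acyl}
For each $\rho$ there are $L$ and $J$ with the following property. If $u,v$ are vertices of $Z$ with $d(u,v)\ge L$, then there is an edge $e$ that has at most $J$ images under those $g\in G$ which move both $u$ and $v$ by at most $\rho$.
\end{lemma}

\begin{proof}
By hyperbolicity, such elements move each point of a geodesic $[u,v]$ by at most some integer $\rho'$. Let $\alpha=\alpha^-e\,\alpha^+$ be a subsegment with $|\alpha^\pm|=2\rho'+1$. Join the ends of $g\alpha$ to the corresponding ends of $\alpha$ by paths $\eta^\pm$ of length at most $\rho'$. The connected graphs $g\alpha^-\cup\eta^-$ and $g\alpha^+\cup\eta^+$ are disjoint, and they are joined both by $ge$ and by $\alpha$. So either $ge\subset\alpha$, or $ge$ lies in a circuit of bounded length that contains an edge of $\alpha$. Fineness and cocompactness bound the number of such edges.
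\end{proof}

\begin{proof}[Proof of Theorem \ref{comb}]
By (2), we may assume that each of the given lines either lies in a vertex space or has a loxodromic period. If a loop has no loxodromic segment, Lemma \ref{elliptic} applies. If it has just one, projection to $Z$ shows that this segment has length $O(m)$. Comparing times, so does the other segment, if there is one, and the quadratic inequality applies.

It remains to treat the words of Lemma \ref{normal} with $a$ and $b$ loxodromic. Fix a vertex $o\in Z$. The sequences $(a^io)$ and $(xb^io)$, for $0\le i\le k$, are quasigeodesics whose corresponding endpoints are $O(m)$ apart. We have $d(o,a^io)=i\tau(a)+O(1)$, where $\tau$ is stable translation length, and likewise for $b$. So if $K_0$ is large then $\tau(a)=\tau(b)$, and by hyperbolicity there is an integer $s$ such that
$$d(a^{i+s}o,xb^io)=O(1)\qquad\text{for } k/4\le i\le 3k/4,$$
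with a bound independent of $K_0$. Hence the elements $a^{-j}xb^jx^{-1}$ with $0\le j\le k/4$ move each point $xb^io$ with $k/4\le i\le k/2$ a bounded distance. These elements lie in $\ker\chi$, so by Lemma \ref{acyl} and (1) they take a bounded number of values. If $K_0$ is large, it follows that $a^px=xb^p$, for some $p\ge1$ depending only on $a$ and $b$.

Fix one solution $x_0$ of this equation, and let $C$ be the centraliser of $a^p$. Then $x=cx_0$ with $c\in C$. We claim that $c$ is a product of $O(m)$ elements from a fixed finite subset of $C$. The quasigeodesic $(a^{pi}o)_{i\in\Z}$ and its translate by $c$ have the same endpoints, so they are uniformly close. Thus, for some $j$ with $|j|=O(m)$, the element $c'=a^{-pj}c$ moves $o$, and therefore every $a^{pi}o$, a bounded distance. By Lemma \ref{acyl}, $c'$ lies in one of finitely many cosets of $C\cap G_e$, for a fixed edge $e$. This group is virtually cyclic, $\chi$ has finite kernel on it, and $|\chi(c')|=O(m)$. The claim follows.

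Rewriting $x$ in this form costs $O(m^2)$. Commuting the powers of $a^p$ past it costs $O(mk)$, and leaves a loop of length $O(m)$.
\end{proof}

\section{Strategy, Splittings and Bounded Cancellation}\label{s:strategy}

In view of Proposition \ref{exp}, the Main Theorem is a consequence of:

\begin{theorem}\label{sharp}
If $\phi$ has no stretched element, then $\G$ satisfies the strip inequality.
\end{theorem}

We shall prove this by induction on a measure of how far $H$ splits over finite groups.

\subsection{Complexity}
A {\em splitting} of an infinite hyperbolic group $H$ will mean a minimal action, without inversions, on a simplicial tree with finite edge stabilisers. It is {\em non-trivial} if the tree is not a point. Vertex stabilisers are quasiconvex, hence hyperbolic. We call a vertex {\em large} if its stabiliser is infinite. One splitting {\em dominates} another if each subgroup that is elliptic in the first is elliptic in the second.

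By \cite{Du} there is a {\em Dunwoody splitting}, in which all large vertices have one-ended stabilisers. It dominates every splitting. Let $Q$ be a common multiple of the orders of the finite subgroups of $H$. With the convention $1/\infty=0$, put
$$\beta(T)=\sum_{e\in H\backslash E(T)}\frac1{|H_e|}\ -\sum_{v\in H\backslash V(T)}\frac1{|H_v|}\ \in\ \tfrac1Q\Z .$$
Forester \cite{Fo} proved that cocompact trees with the same elliptic subgroups are related by elementary collapses and expansions, and these moves do not change $\beta$. We write $\beta(H)$ for the value of $\beta$ on Dunwoody splittings.

\begin{lemma}\label{beta}
Let $T$ and $T'$ be splittings of $H$.
\begin{enumerate}
\item There are at most $6Q\beta(T)$ orbits of directions at branch points of $T$. In particular $\beta(T)\ge0$, and $\beta(T)>0$ if $T$ is non-trivial and has a large vertex.
\item If $T$ dominates $T'$, then $\beta(T)\ge\beta(T')$. If equality holds and the trees have equally many orbits of large vertices, then they have the same elliptic subgroups.
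\item If $v$ is a large vertex of a non-trivial splitting, then $\beta(H_v)<\beta(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T$ is a point then $\beta(T)=0$. Otherwise, share each edge term equally between the ends of the edge. A vertex of finite valence $d\ge2$ then contributes $(d/2-1)/|H_v|$, which is at least $d/(6|H_v|)$ if $d\ge3$. A large vertex contributes at least $1/(2Q)$ for each orbit of directions. This proves (1).

For each large vertex $v$ of $T'$, let $T_v$ be the minimal $H_v$-subtree of $T$. Blowing up each $v$ to $T_v$ gives a tree with the same elliptic subgroups as $T$. Hence $\beta(T)=\beta(T')+\sum\beta(T_v)$, where the sum is over orbits. If $\beta(T_v)=0$, then $T_v$ is a point or has no large vertex, and (2) follows. If $T$ is a Dunwoody splitting then so is each $T_v$, and (3) follows.
\end{proof}

\subsection{Equivariant maps}
We say that $f:T\to T$ {\em represents} $\phi$ if $f(hx)=\phi(h)f(x)$ for all $h\in H$, and $f$ sends vertices to vertices and each edge linearly onto a geodesic, possibly a point. The following is a form of Cooper's lemma \cite{Co}.

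\begin{lemma}[Bounded Cancellation]\label{bcl}
If $f$ represents $\phi$ on a splitting $T$, then there is a constant $B>0$ such that $f([y,z])$ lies in the $B$-neighbourhood of $[f(y),f(z)]$ for all $y,z\in T$.
\end{lemma}

\begin{proof}
Since $\phi$ is injective and edge stabilisers are finite, the midpoint of each edge has finite preimage. The midpoints in $f(T)$ form finitely many $\phi(H)$-orbits, so these preimages have bounded diameter. Let $x\in[y,z]$. If a midpoint separates $f(x)$ from $[f(y),f(z)]$, then it has a preimage on each side of $x$, and so it is boundedly close to $f(x)$.
\end{proof}

\subsection{Vertex tori}
A {\em vertex torus} is a subgroup $V\ast_\psi$ of $\G$, where $V$ is a vertex stabiliser in a non-trivial splitting and $\psi$ is an iterate of $\phi$ with $\psi(V)\subset V$. Lemma \ref{beta}(3) will allow us to assume:
\begin{equation}\label{IH}
\text{\em every vertex torus satisfies the strip inequality.}
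\end{equation}

Let $f$ represent $\phi$ on a non-trivial splitting $T$. The forest $\mathbf T=\G\times_HT$ has one component for each vertex of the Bass--Serre tree of $\G$. The formula $F(g,x)=(gt,f(x))$ defines a $\G$-equivariant map $\mathbf T\to\mathbf T$. Let $\mathcal V$ be the quotient of the vertex set of $\mathbf T$ by the identifications $v\sim F(v)$.

\begin{lemma}\label{stab}
The stabiliser of each point of $\mathcal V$ contains a conjugate of a vertex torus with finite index.
\end{lemma}

\begin{proof}
There are finitely many $H$-orbits of vertices, so after translation the point is represented by some $(1,v)$ with $f^p(v)=hv$. Put $s=t^ph$. Then $s(1,v)=F^p(1,v)$, so $s$ fixes the point. An element of $\ker\chi$ fixes the point if and only if it fixes $s^k(1,v)$ for some $k\geq0$, that is, if and only if it lies in some $s^kH_vs^{-k}$. Thus $\langle H_v,s\rangle$ has finite index in the stabiliser.
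\end{proof}

\begin{lemma}\label{isom}
Assume \eqref{IH}. If $f$ is injective and sends edges to edges, then $\G$ satisfies the strip inequality.
\end{lemma}

\begin{proof}
Identify every $x\in\mathbf T$ with $F(x)$. The quotient is an increasing union of copies of $T$, so it is a tree. Its vertex set is $\mathcal V$, and $\G$ acts on it with finitely many orbits of edges. The stabiliser of an edge in $\ker\chi$ is an increasing union of groups of order at most $Q$. Theorem \ref{comb} applies.
\end{proof}

\section{One-Ended Groups}\label{s:one}

\begin{proposition}\label{one}
If $H$ is one-ended and $\phi$ is an automorphism, then $\G$ satisfies the strip inequality.
\end{proposition}

We use the canonical JSJ tree; see \cite{Bo1} and \cite[Sections 3.3 and 4.1]{GL}, where torsion is allowed. This is a cocompact $H$-tree with two-ended edge stabilisers, possibly a point. It is invariant under automorphisms, so the action extends to $\G$. Each vertex stabiliser $H_v$ is two-ended, rigid or quadratically hanging. In the rigid case, the image of $\G_v$ in $\mathrm{Out}(H_v)$ is finite. In the quadratically hanging case, $H_v$ maps with finite kernel onto the group of a compact hyperbolic 2-orbifold, and the commensurability classes of incident edge groups are exactly those of the boundary subgroups.

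\begin{proof}
We first refine the tree using Nielsen--Thurston theory, as in \cite{DK}. A quadratically hanging group $H_v$ has a characteristic subgroup of finite index of the form $\pi_1\Sigma$, with $\Sigma$ a compact orientable surface. Conjugation by $\G_v$ induces a virtually cyclic group of mapping classes of $\Sigma$. If this group is infinite, it preserves the canonical reduction system of a normal infinite cyclic subgroup. Then $\G_v$ acts on the tree dual to the lifts of this system, with the incident edge groups elliptic, and we blow up $v$ accordingly. After this, each vertex $v$ with $H_v$ non-elementary is of one of two types:
\begin{enumerate}
\item[(a)] some element of $\G_v\ssm H_v$ centralises a subgroup of finite index in $H_v$;
\item[(b)] $\G_v$ is virtually the fundamental group of the mapping torus of a pseudo-Anosov map of a compact surface, whose boundary subgroups correspond to the incident edge groups.
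\end{enumerate}

The edges whose $H$-stabilisers lie in a given commensurability class form a subtree, called a {\em cylinder}. The cylinders and the non-elementary vertices are the vertices of a bipartite $\G$-tree, the tree of cylinders \cite{GL}. The $\G$-stabiliser of a cylinder meets $H$ in a two-ended group, so it is virtually abelian. Let $L_v$ be the set of cylinders containing $v$. We shall construct a fine hyperbolic $\G_v$-graph $Z_v$ that has $L_v$ among its vertices.

In case (a), we may take the centralised subgroup to be normal in $\G_v$. Its centraliser is then normal and meets $H_v$ in a finite group. So $\G_v$ has a normal subgroup $\langle z\rangle$ with $\chi(z)\ne0$. The element $z$ is necessarily central, and hence it fixes $L_v$ pointwise. The quotient $\G_v/\langle z\rangle$ contains $H_v$ with finite index, and the elements of $L_v$ have distinct maximal two-ended stabilisers in it. It is therefore hyperbolic relative to these stabilisers \cite[Theorem 7.11]{Bo2}. Let $Z_v$ be its coned-off Cayley graph.

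In case (b), Thurston's hyperbolisation theorem \cite{Th} and Mostow--Prasad rigidity show that $\G_v$ acts on $\mathbb H^3$ as a lattice, with finite kernel. The set of parabolic points is identified with $L_v$. Let $Z_v$ be the Cayley graph of $\G_v$ with the cusp subgroups coned off.

Form $Z$ from an equivariant family of the graphs $Z_v$ by identifying cone points that represent the same cylinder. The pieces are glued at cut points in the pattern of a tree, so $Z$ is fine and hyperbolic and each $Z_v$ is convex. Edge stabilisers meet $H$ in finite groups, and vertex stabilisers are virtually abelian. An element that is hyperbolic on the tree of cylinders is loxodromic on $Z$. Any other element fixes a cone point or preserves some $Z_v$, and on $Z_v$ it is loxodromic or has a power that fixes a vertex. Now apply Theorem \ref{comb} and Lemma \ref{abelian}.
\end{proof}

\section{Train Tracks, Forks and Links}\label{s:tt}

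\begin{proposition}\label{auto}
Assume \eqref{IH}. If $H$ has infinitely many ends and $\phi$ is an automorphism, then $\G$ satisfies the strip inequality.
\end{proposition}

The analysis of illegal turns and Nielsen paths in this section follows a method that goes back to \cite{BeH}, \cite{BFH} and \cite{Br}, and that was carried out for free products by Dahmani and Li \cite{DL}. We give the details because we must allow finite edge groups, and because we need the peripheral subgroups to act on trees.

The following observation will be used several times. Suppose that a $\phi$-equivariant map sends an $H$-orbit with finite stabilisers into itself. Then it is a bijection of that orbit, since $\phi$ is onto and the stabilisers all have the same order.

\subsection{The train track map}
Lyman \cite{Ly} proved that a homotopy equivalence of a finite graph of groups with finite edge groups can be represented by a relative train track map. Apply this to $\phi$ and a Dunwoody splitting, and collapse all strata but the highest. We obtain a non-trivial splitting $T$ and a representative $f$ with irreducible transition matrix, such that each $f^k$ is injective on each edge. The splitting $T$ dominates its twist by $\phi$, so by Lemma \ref{beta}(2) the two have the same elliptic subgroups. Hence $f$ permutes the large vertices.

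Let $\lambda$ be the Perron--Frobenius eigenvalue. If $\lambda=1$, then $f$ sends edges to edges and permutes their orbits. By the observation above it is an automorphism of $T$, and Lemma \ref{isom} applies. So we assume that $\lambda>1$, and metrise $T$ so that $f$ stretches every edge by $\lambda$.

Two directions at a vertex lie in the same {\em gate} if some $f^k$ identifies them. A gate contains at most $Q$ directions from each orbit, so it is finite. A turn is {\em illegal} if its directions lie in the same gate, and a geodesic is {\em legal} if it takes no illegal turn. For a geodesic $\sigma$, let $i(\sigma)$ be its number of illegal turns, let $\sigma_k$ be the geodesic joining the endpoints of $f^k(\sigma)$, and put
$$\ell(\sigma)=\lim_{k\to\infty}\lambda^{-k}|\sigma_k| .$$
Then $i(\sigma_1)\le i(\sigma)$ and $\ell(\sigma_1)=\lambda\ell(\sigma)$, and $\ell$ defines a pseudometric on $T$.

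Put $c=B/(\lambda-1)$. Lemma \ref{bcl} holds for $f^k$ with constant $c\lambda^k$. So if $\mu\subset\sigma$ is legal, at most $c\lambda^k$ is cancelled from each end of $f^k(\mu)$ when $f^k(\sigma)$ is tightened. Hence, for any legal subsegments $\mu$ with disjoint interiors,
\begin{equation}\label{legal}
\sum_\mu\max\{|\mu|-2c,\,0\}\le\ell(\sigma).
\end{equation}

\subsection{Forks}
A {\em fork} is a geodesic $\nu$ with $\ell(\nu)=0$ that consists of two legal legs of equal length meeting at an illegal turn, the {\em apex}. Its endpoints need not be vertices. The length of a leg is the {\em radius}. Corresponding interior points of the two legs are identified by some $f^k$, as are the outward directions at these points. In particular, the radius is at most $c$. A fork is {\em persistent} if no $f^k$ identifies its endpoints. If $\nu$ is persistent then so is $\nu_1$, and a persistent fork is not contained in a larger fork.

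\begin{lemma}\label{forks}
There are finitely many orbits of persistent forks. There is $N_0$ such that if $f^{N_0}$ does not identify the endpoints of a fork $\nu$, then the smallest edge-path containing $\nu$ contains a persistent fork that contains $\nu$.
\end{lemma}

\begin{proof}
We claim that these smallest edge-paths form finitely many orbits. There are finitely many orbits of illegal turns. Move outwards from the apex along both legs at equal speed. A choice has to be made only when one of the two points is a vertex, and this happens boundedly often. The two points are distinct and are identified by some $f^k$, so they are not both large. At a point that is not large there are finitely many directions, and a choice there determines the direction at the other point up to its gate. This proves the claim.

Each of these edge-paths contains a largest fork, which is the only one that can be persistent. If it is not persistent, a single power of $f$ identifies the endpoints of all the forks in that path.
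\end{proof}

The endpoints of persistent forks form an $f$-invariant set with finitely many orbits. We subdivide $T$ to make them vertices; Lemma \ref{forks} applies equally to the subdivided tree. We also replace $f$ by a power so that $\nu\mapsto\nu_1$ is idempotent on the set of orbits of oriented persistent forks.

A {\em link} is a persistent fork whose orbit lies in the image of this map. Thus $\nu_1$ is a translate of $\nu$ for each oriented link $\nu$. By our observation, $f$ induces permutations of the links, of their endpoints, and of their initial and terminal directions. In particular, when two links are concatenated without backtracking, the turn between them is legal.

For a geodesic edge-path $\sigma$, let $\|\sigma\|$ be the least $r$ such that its endpoints are joined by a concatenation of $r$ edges and any number of links. Clearly $\ell(\sigma)$ and $\|\sigma_1\|$ are $O(\|\sigma\|)$.

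\begin{lemma}[Steady Turns]\label{steady}
There is $N\ge1$ such that for every geodesic edge-path $\sigma$,
$$\|\sigma_N\|=O\big(\ell(\sigma)+i(\sigma)-i(\sigma_N)\big).$$
If $\ell(\sigma)=0$ and $i(\sigma)=i(\sigma_N)$, then $\sigma_N$ is a concatenation of links.
\end{lemma}

\begin{proof}
Choose $N\ge N_0$ so that $(4c+1)\lambda^{-N}$ is less than the length of every edge. We may assume that $\sigma$ is not a point. Put $\Delta=i(\sigma)-i(\sigma_N)$, divide $\sigma$ into maximal legal segments, and fix a way of tightening $f^N(\sigma)$. A segment {\em survives} if a non-degenerate part of its image remains. An illegal turn is {\em steady} if both adjacent segments survive and their remains meet at an illegal turn of $\sigma_N$. At most $2\Delta$ illegal turns are not steady.

At a steady turn, the parts of $\sigma$ that have been cancelled on the two sides have a common length $\rho\ge0$, and further cancellation occurs later. So a slightly larger radius gives a fork whose endpoints are not identified by $f^N$. By Lemma \ref{forks}, the turn is the apex of a persistent fork $\nu\subset\sigma$. Since $\nu_N$ has radius at most $c$, the radius of $\nu$ lies in $(\rho,\rho+c\lambda^{-N}]$.

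Mark two vertices in each maximal legal segment $\mu$, one for each end. If the end is a steady turn, mark the endpoint of its fork; otherwise mark the end itself. Call $\mu$ {\em good} if it survives, its remains have length at most $2c+1$, and each of its ends is a steady turn or an endpoint of $\sigma$. The marks in a good segment are within $(4c+1)\lambda^{-N}$ of each other, so they coincide.

By \eqref{legal} applied to $\sigma_N$, at most $4\Delta+\lambda^N\ell(\sigma)$ segments are not good. By \eqref{legal} applied to $\sigma$, their total length is $O(\Delta+\ell(\sigma))$. Now $\sigma$ is homotopic to a concatenation of persistent forks and of the paths between the marks in these segments. Applying $f^N$ gives the estimate.

If $\Delta=\ell(\sigma)=0$, then every segment is good and its mark lies in the part that survives. The images of the marks then divide $\sigma_N$ into links.
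\end{proof}

\subsection{Classes}
Consider the vertices that are large or are endpoints of links. Two of these are in the same {\em class} if they are joined by a chain of links. Since $f$ permutes these vertices and the links, $\G$ acts on them, with $t^{-1}$ acting as $f$, and it permutes the classes. For a class $C$, let $T_C$ be its convex hull, which is the union of $C$ and its links. The stabiliser $H_C$ acts cocompactly on $T_C$, and there are finitely many $H$-orbits of classes.

\begin{lemma}\label{classes}
Let $C$ be a class.
\begin{enumerate}
\item The geodesic between any two vertices of $C$ is a concatenation of links.
\item The intersection of $T_C$ with a legal path, or with $T_{C'}$ for $C'\ne C$, has diameter at most $6c$.
\item If $v$ is a vertex and $H_v\cap H_C$ is infinite, then $v\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each edge lies in finitely many links. So there are finitely many orbits of pairs of consecutive links that backtrack, and $f$ permutes these orbits. If $\sigma$ is obtained by tightening such a pair, then $\sigma_{kN}$ is a translate of $\sigma$ for some $k\ge1$. Thus $\ell(\sigma)=0$ and $i(\sigma_j)$ is constant. By Lemma \ref{steady}, $\sigma_{kN}$ is a concatenation of links, and hence so is $\sigma$. It follows that a chain of links of least total length between two vertices does not backtrack. This proves (1).

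Every segment of $T_C$ lies in a geodesic as in (1). The illegal turns of such a geodesic are exactly the apexes of its links, and they occur at intervals of at most $2c$. This deals with legal paths. A segment of $T_C\cap T_{C'}$ of length more than $6c$ would contain a link of $C$ and a link of $C'$ with the same apex. These are nested and persistent, hence equal. This proves (2).

In (3), we have $v\in T_C$, because edge stabilisers are finite. Suppose that $v\notin C$ and take $x\in C$. The elements $h\in H_v\cap H_C$ give infinitely many different turns at $v$ in geodesics $[x,hx]$. By (1), each of these turns is interior to a link containing the first edge of $[v,x]$. But there are only finitely many such links.
\end{proof}

\begin{lemma}\label{periph}
The stabiliser $\G_C$ of each class satisfies the strip inequality.
\end{lemma}

\begin{proof}
The map $f$ takes each link to a translate of itself and creates no backtracking between consecutive links. So by Lemma \ref{classes}(1), $\G_C$ preserves distances between points of $C$. The action therefore extends to an isometric action on $T_C$. This action is simplicial, since on each link an element of $\G_C$ agrees with an element of $H$. Edge stabilisers meet $H$ in finite groups. By Lemma \ref{classes}(3), each vertex stabiliser is virtually cyclic or is a vertex torus. Theorem \ref{comb} applies.
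\end{proof}

\subsection{Flaring}

\begin{lemma}\label{flare}
For every $\Lambda$ there is $k$ such that $\Lambda\|\sigma_k\|\le\max\{\|\sigma\|,\|\sigma_{2k}\|\}$ for all geodesic edge-paths $\sigma$.
\end{lemma}

\begin{proof}
Let $r=\|\sigma\|$. Then $\sigma$ is obtained by tightening a concatenation of $r$ edges and at most $r+1$ geodesic chains of links, and by minimality these chains lie in distinct classes. Let $I$ be the total number of links. For each $j\ge0$, the path $\sigma_j$ is obtained by tightening $r$ legal paths and at most $r+1$ geodesic chains, again in distinct classes and again with $I$ links in all.

By planarity, only $O(r)$ pairs of these pieces cancel against each other. By Lemma \ref{classes}(2), each such pair removes a bounded length from the chains. Hence $i(\sigma_j)=I+O(r)$, uniformly in $j$, and so $i(\sigma)-i(\sigma_j)=O(\|\sigma\|)$.

Now sum the estimate of Lemma \ref{steady} over $\sigma_0,\dots,\sigma_{j-N}$. The terms in $\ell$ form a geometric series with sum $O(\ell(\sigma_j))$. The terms in $i$ telescope to at most $N(i(\sigma)-i(\sigma_j))$. Since $\|\sigma_0\|,\dots,\|\sigma_{N-1}\|$ are $O(\|\sigma\|)$, there is a constant $A$ such that, for all $\sigma$ and $j$,
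$$\|\sigma_0\|+\dots+\|\sigma_j\|\le A\big(\|\sigma_0\|+\|\sigma_j\|\big).$$
Put $a_j=\|\sigma_{k-j}\|+\|\sigma_{k+j}\|$. This inequality gives $\|\sigma_k\|\le Aa_j$ for $1\le j\le k$, and also $a_1+\dots+a_k\le Aa_k$. Thus $k\|\sigma_k\|\le A^2a_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{auto}]
Each $H_C$ acts cocompactly on a subtree of $T$, and each of its vertex stabilisers is finite or is a full vertex stabiliser of $H$. It is therefore undistorted in $H$, hence quasiconvex. It has infinite index, because $T$ contains long legal paths and $T_C$ does not.

If $C\neq C'$, then $H_C\cap H_{C'}$ preserves either the bounded set $T_C\cap T_{C'}$ or the bridge between the two subtrees, so it fixes a vertex. By Lemma \ref{classes}(3) it is finite. So by \cite[Theorem 7.11]{Bo2}, $H$ is hyperbolic relative to the infinite groups $H_C$. The coned-off Cayley graph $\hat H$ is equivariantly quasi-isometric to the graph obtained from $T$ by identifying each class to a point, since both are connected cocompact $H$-graphs with the same infinite vertex stabilisers. Distance in the latter graph is $\|\cdot\|$, and $f$ corresponds to the quasi-isometry of $\hat H$ induced by $\phi$.

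We now apply the combination theorem of Mj and Reeves \cite{MR}, which extends that of Bestvina and Feighn \cite{BF}. For an automorphism that permutes the peripheral subgroups, it says that $\G$ is hyperbolic relative to their mapping tori provided that two conditions hold in the associated line of copies of $\hat H$. Thin hallways of some fixed length $2k$ must flare by a fixed factor greater than 1 once their girth is large. Hallways bounded by cone points must do so whatever their girth.

The rungs of a thin hallway of length $2k$ differ by a bounded amount from a sequence $\sigma_0,\dots,\sigma_{2k}$. So the first condition follows from Lemma \ref{flare}, with $\Lambda$ large compared to the constants of the quasi-isometry. The second follows likewise: distinct classes are a distance at least 1 apart, so the quasi-isometry is bi-Lipschitz on cone points.

Thus $\G$ is hyperbolic relative to a finite, possibly empty, family of groups $\G_C$. Lemma \ref{periph} and Corollary \ref{relhyp} complete the proof.
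\end{proof}

\section{Conditioning a Non-Surjective Endomorphism}\label{s:cond}

We say that $\phi$ is {\em full} if no $\phi^k(H)$ fixes a point in a non-trivial splitting. The purpose of this section is to represent a full, non-surjective endomorphism by an injective map. For free groups, such representatives were constructed by Mutanguha \cite{Mu}, and we borrow his idea of collapsing the short natural edges in the minimal subtree of $\phi^k(H)$.

We shall use the fact that one-ended hyperbolic groups are {\em co-Hopfian}: their injective endomorphisms are onto. This is due to Sela \cite{Se} in the torsion-free case and to Moioli \cite{Moi} in general. It is not needed for the Corollary in the introduction.

\begin{proposition}\label{imm}
Suppose that $H$ has infinitely many ends and that $\phi$ is full and not onto. Then $\phi$ has an injective representative $f$ on a non-trivial splitting, such that either $f$ sends edges to edges, or some power of $f$ sends every edge to a path of at least two edges.
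\end{proposition}

Let $T$ be a Dunwoody splitting, with edges of length 1. Finite and one-ended subgroups are elliptic in $T$, so $\phi$ has a representative $f$ on $T$. Let $M\ge1$ be a Lipschitz constant for $f$, and let $B$ be as in Lemma \ref{bcl}. Put $H_k=\phi^k(H)$ and let $T_k\subset T$ be its minimal subtree. Via $\phi^k$, this is a non-trivial splitting of $H$. Since $H$ has infinitely many ends, $T_k$ is not a line and has no fixed end.

A vertex of $T_k$ is {\em natural} if it is a branch point or if its stabiliser in $H_k$ exchanges its two edges. The natural vertices divide $T_k$ into {\em natural edges}, each with a branch point at one end at least. By Lemma \ref{beta}, there are at most $6Q\beta(H)$ orbits of natural edges.

\begin{lemma}\label{long}
The lengths of the natural edges of the trees $T_k$ are unbounded.
\end{lemma}

\begin{proof}
Suppose not. Then the graphs $H_k\backslash T_k$ have bounded size. Inclusion induces maps $H_{k+1}\backslash T_{k+1}\to H_k\backslash T_k$. These are onto: if an orbit of edges were missed, then collapsing the other orbits would give a non-trivial splitting in which $\phi(H)$ is elliptic. So for large $k$ they are isomorphisms of graphs. The vertex groups decrease along each sequence of corresponding vertices. Hence, for large $k$, each vertex of $T_{k+1}$ either has the same finite stabiliser in $H_{k+1}$ and $H_k$, or has infinite stabiliser in both.

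As a splitting of $H$, the tree $T_k$ dominates $T_{k+1}$. By Lemma \ref{beta}(2), for large $k$ these splittings all have the same elliptic subgroups. Let $V_1,\dots,V_r$ represent the conjugacy classes of their infinite vertex groups. The isomorphism of graphs shows that $\phi$ maps each $V_i$ into a conjugate of $V_{\pi(i)}$, for some permutation $\pi$.

Now $\phi^k(V_i)$ lies in a one-ended vertex group $A$ of $T$, and $A$ lies in a conjugate of $V_{\pi^k(i)}$. Continuing round the cycle of $\pi$, we obtain injections $A\to V_i\to A$. Since $A$ is co-Hopfian, $V_i\cong A$. So $V_i$ is co-Hopfian too, and each of the maps $V_i\to V_{\pi(i)}$ is onto. Thus every vertex of $T_{k+1}$ has the same stabiliser in $H_{k+1}$ as in $H_k$.

It follows that if $h\in H_k$ and $hT_{k+1}$ meets $T_{k+1}$, then $h\in H_{k+1}$. The translates of $T_{k+1}$ cover the connected graph $T_k$, so $H_{k+1}=H_k$. This contradicts the assumption that $\phi$ is not onto.
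\end{proof}

\begin{lemma}\label{natural}
There is a representative $g$ of $\phi$ on $T_k$, with its natural vertices and edges, such that $d(g(x),f(x))\le B$ for every natural vertex $x$.
\end{lemma}

\begin{proof}
Choose $h\in H_k$ with $\phi(h)$ hyperbolic on $T$. Each component of $T_k\ssm\{x\}$ contains the axis of a conjugate $h'$ of $h$, and the image of this axis under $f$ contains the axis of $\phi(h')$. So the component contains a point $y$ with $f(y)\in T_k$ and $d(f(x),f(y))>B$.

If $x$ is a branch point, take such points in three components. By Lemma \ref{bcl}, the median of their images is a branch point of $T_k$ within $B$ of $f(x)$. If instead $s\in H_k$ exchanges the two edges at $x$, then the projection of $f(x)$ to $[f(y),f(sy)]$ is within $B$ of $f(x)$. The element $\phi(s)$ fixes this projection and moves the direction towards $f(y)$, so the projection is a natural vertex.

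A natural vertex nearest to $f(x)$ is fixed by the image under $\phi$ of the stabiliser of $x$, because no element of $H_k$ inverts a natural edge. So we can define $g(x)$ equivariantly to be such a vertex, and extend linearly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{imm}]
The number of orbits of natural edges is bounded and their lengths are not. So there exist $k$ and $L\ge4B$ such that some natural edge of $T_k$ is longer than $L$, but none has length in $(L,ML+2B]$. Call a natural edge {\em short} if its length is at most $L$. Then $g$ sends short edges to paths of short edges.

Let $Y$ be the union of the natural edges that some power of $g$ sends into the union of the short edges. Since $\phi$ is full, $Y\ne T_k$. Collapsing the components of $Y$, we obtain a non-trivial splitting and a representative of $\phi$ that collapses no edge.

If this representative were not injective, it would not be locally injective, and there would be distinct natural edges $e,e'$ such that $g(e)\cap g(e')$ contains a natural edge $e''$ that is not short. Apart from segments of length $B$ at its ends, $e''$ would lie in $f(e)\cap f(e')$. By Lemma \ref{bcl}, this intersection lies within $B$ of $f(x)$, where $x$ is any vertex between $e$ and $e'$. Hence $|e''|\le4B$, a contradiction.

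Among all injective representatives of $\phi$ on non-trivial splittings, now choose $f:T\to T$ with the fewest orbits of edges. Consider the edges $e$ for which the length of $f^j(e)$ is bounded. If these form a proper, non-empty subset, then collapsing them gives an injective representative with fewer orbits. If there are none, a power of $f$ lengthens every edge. If they are all of the edges, then for large $j$ the subtree $f^j(T)$ contains only edges whose image is a single edge. By fullness, $f^j(T)$ meets every orbit of edges, so $f$ sends edges to edges.
\end{proof}

\section{Overlaps and Corridors}\label{s:corr}

In this section $f$ is an injective representative of $\phi$ on a non-trivial splitting $T$ with edges of length 1, and $2\le|f(e)|\le M$ for every edge $e$. We assume that $\phi$ has no stretched element.

\subsection{The Overlap Lemma}
The following lemma plays the role of the stability of pullbacks in \cite{Mu}. Its proof is in the spirit of recognisability arguments for substitutions \cite{Mos}.

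\begin{lemma}[Overlap Lemma]\label{overlap}
There are integers $N_1,D\geq1$ such that $f^{N_1}(T)\cap gf^{N_1}(T)$ has diameter at most $D$ for all $g\in H\ssm\phi(H)$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be a set of representatives for the orbits of edges, and put $\kappa=|\mathcal E|$ and $\theta=1/(4M\kappa)$. A {\em block of level $j$} is a path $f^j(e)$, where $e$ is an edge. Any two blocks are nested or have no edge in common.

We claim that a geodesic edge-path $\sigma\subset f^k(T)$ with $0<|\sigma|<2^k$ contains a block of length at least $\theta|\sigma|$. Indeed, $\sigma$ is the union of its maximal blocks, and there are at most $2M$ of these at each level. For each orbit of edges, the length of a block at least doubles from one level to the next. So $|\sigma|$ is at most $4M\kappa$ times the length of the longest block in $\sigma$.

Suppose that the lemma is false. Take a large integer $r$, then $k$ with $2^k>r$, and then $g\notin\phi(H)$ such that $f^k(T)\cap gf^k(T)$ contains a segment of length $r$. For each $i\ge0$, the intersection $f^{k+i}(T)\cap\phi^i(g)f^{k+i}(T)$ also contains such a segment. Applying the claim twice, we find blocks
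$$P=\phi^j(h)f^j(e),\qquad P'=\phi^{j'}(h')f^{j'}(e')\qquad(e,e'\in\mathcal E),$$
with lengths in $[\theta^2r,r]$, such that $\phi^i(g)P'\subset P$. The element
$$g_i=\phi^j(h)^{-1}\phi^i(g)\phi^{j'}(h')$$
carries $f^{j'}(e')$ into $f^j(e)$. Both $j$ and $j'$ are at least $\log_M(\theta^2r)$. So for $i<\log_M(\theta^2r)$ we have $g_i\in\phi^i(H)\ssm\phi^{i+1}(H)$, and these elements are distinct.

The number of possibilities for $(e,j,e',j')$ is bounded independently of $r$. So as $r\to\infty$, arbitrarily many of the $g_i$ carry one block into another, at most $\theta^{-2}$ times as long, all with the same orientation. At most $Q$ of them give the same image. Comparing two whose images are distinct and closest together, we obtain for any $\varepsilon>0$ a block $P_0$ of level at least $\kappa$ that lies in the axis of a hyperbolic element $u$ with translation length $\tau(u)\le\varepsilon|P_0|$.

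Define $P_0\supset P_1\supset\dots\supset P_\kappa$ by passing each time to a longest block one level lower. Each has length at least $M^{-\kappa}|P_0|$. Two of them, $P_a$ and $P_{a+p}$, come from the same orbit of edges, so $f^p(P_{a+p})=hP_a$ for some $h\in H$. The injective map $f'=h^{-1}f^p$ represents an iterate $\psi$ of $\phi$, and it takes the axis of $u$ onto the axis of $\psi(u)$. Both axes contain $P_a$, and
$$2\tau(u)\le\tau(\psi(u))\le M^\kappa\tau(u).$$

If $\varepsilon$ is small, the commutators $[\psi(u),u^i]$ with $0\le i\le Q$ all fix an edge in the middle of $P_a$. Two of them coincide, so $\psi(u)$ commutes with a non-zero power of $u$, and the two axes are equal. Hence $\psi$ maps the two-ended stabiliser of this axis into itself, and it at least doubles translation lengths. Lemma \ref{two} provides a stretched element, contrary to our assumption.
\end{proof}

\subsection{Corridors}
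Recall $\mathbf T$, $F$ and $\mathcal V$ from Section \ref{s:strategy}. Let $W$ be the connected 2-complex obtained from $\mathbf T$ by identifying each vertex $v$ with $F(v)$ and then, for each edge $e$, attaching a 2-cell between $e$ and $F(e)$. Its vertex set is $\mathcal V$, and $\G$ acts on it cocompactly with finite edge stabilisers. We estimate area in $W$ using corridors and the ancestry of their edges, in the manner of \cite{BG1}.

\begin{proposition}\label{linear}
Every loop of length $n$ in $W$ bounds a diagram with $O(n)$ 2-cells.
\end{proposition}

\begin{proof}
Lift the loop to a closed path $\gamma$ consisting of $n$ {\em horizontal} edges of $\mathbf T$ and some {\em vertical} steps between vertices $v$ and $F(v)$. It projects to a loop in the Bass--Serre tree of $\G$. So if we draw $\gamma$ as the boundary of a disc, we can pair the vertical steps by disjoint bands, in such a way that paired steps cross the same edge of that tree in opposite directions.

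If a band $S$ joins the steps at $x$ and $y$, its {\em bottom} is the geodesic $[x,y]\subset\mathbf T$ and its {\em top} is the geodesic $F([x,y])$. We fill $S$ with a {\em corridor} that has one 2-cell for each edge of the bottom. Each complementary region is bounded by a loop in a component of $\mathbf T$, and so needs no 2-cells. Its {\em sides} are tops, bottoms and horizontal edges of $\gamma$.

Choose the pairing to minimise the total length $A$ of the bottoms. We must show that $A=O(n)$. If some bottom is a point, we can cut $\gamma$ there into two loops with fewer vertical steps and treat these separately. So we assume that this does not happen.

In each region, fix a free reduction of the boundary loop. This pairs its edges without crossings. The edges of one side that are paired with edges of a given other side form a segment, which we call a {\em contact}. There is no contact between two bottoms, nor between the tops of two corridors that lie over the same edge of the Bass--Serre tree. For in either case, since $f$ is injective, the two bottoms $[x,y]$ and $[x',y']$ would cross an edge in opposite directions, and pairing $x$ with $y'$ and $x'$ with $y$ would reduce $A$.

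The tops have total length at least $2A$. At most $A$ of their edges are paired with edges of bottoms, and at most $n$ with edges of $\gamma$. Hence
$$A\le n+A',$$
where $A'$ is the number of edges of tops that are paired with edges of other tops.

To bound $A'$, we first count contacts. Call a region {\em regular} if its only sides are one top and one bottom, and {\em special} otherwise. The regions are the vertices of a tree whose edges are the corridors. Each leaf contains a horizontal edge of $\gamma$, so the valences that are at least 3 have sum at most $3n$. The regular regions join the corridors into maximal stacks. The lowest bottom of a stack lies in a region that has valence at least 3 or contains a horizontal edge of $\gamma$. So there are at most $5n$ stacks, and the special regions have at most $11n$ sides in all. By planarity they contain at most $22n$ contacts. {\em Mark} each edge of a bottom that is the first or last edge of one of these contacts. There are at most $44n$ marked edges.

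The {\em parent} of an edge in the top of a corridor is the edge of the bottom whose image contains it. Identifying edges of bottoms with the edges of tops to which they are paired, we can speak of ancestors and descendants. Cut each contact between two tops into segments of length $D+1$ and a remainder of length at most $D$.

Let $I$ be one of these segments, regarded as lying in either of the two tops. The parents of its edges form a segment of the bottom. If none of them is marked, then this segment is paired with a segment of a single top, and we can repeat the step. Suppose that, on both sides of $I$, we meet no marked edge for $N_1$ generations. Then $I$ lies in the images under $F^{N_1}$ of two components of $\mathbf T$. The paths from these components to the one containing $I$ arrive along different edges of the Bass--Serre tree. So the two images have the form $hf^{N_1}(T)$ and $h'f^{N_1}(T)$ with $h^{-1}h'\notin\phi(H)$, and this contradicts the Overlap Lemma.

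Thus each segment $I$ contains a descendant of a marked edge within $N_1$ generations. There are at most $44N_1M^{N_1}n$ such descendants. Hence $A'=O(n)$.
\end{proof}

\begin{corollary}\label{expanding}
If \eqref{IH} holds, then $\G$ satisfies the strip inequality.
\end{corollary}

\begin{proof}
By Proposition \ref{linear}, the 1-skeleton of $W$ is hyperbolic. It is also fine, because a circuit of given length bounds a disc with boundedly many 2-cells and each edge lies in finitely many 2-cells. Edge stabilisers are finite, so $\G$ is hyperbolic relative to the infinite stabilisers of points of $\mathcal V$, by Bowditch's definition \cite{Bo2}. Apply Lemma \ref{stab} and Corollary \ref{relhyp}.
\end{proof}

\section{The Proof of the Main Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $H$ is finite or two-ended, then $\phi$ is an automorphism (Lemma \ref{two}) and $\G$ is virtually abelian, so Lemma \ref{abelian} applies. If $H$ is one-ended, then it is co-Hopfian and Proposition \ref{one} applies.

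For the remaining groups, we fix $Q$ and argue by induction on the non-negative integer $Q\beta(H)$. Vertex tori are subgroups of $\G$, so by Proposition \ref{exp} the endomorphisms defining them have no stretched elements. Thus \eqref{IH} holds, by Lemma \ref{beta}(3) and the cases already treated.

If $\phi$ is onto, we apply Proposition \ref{auto}. If $\phi$ is not full, then some $\phi^k(H)$ lies in a vertex group $V$ of a non-trivial splitting, and the vertex torus $V\ast_{\phi^k}$ has finite index in $\G$. Otherwise Proposition \ref{imm} provides an injective representative. If this sends edges to edges, we apply Lemma \ref{isom}. If not, we replace $\phi$ by a power and apply Corollary \ref{expanding}.
\end{proof}

The strip inequality includes the quadratic isoperimetric inequality. So Theorem \ref{sharp} and Proposition \ref{exp} together prove the Main Theorem and its Corollary.

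\section{Glossary of Constants}

$Q$ -- a common multiple of the orders of the finite subgroups of $H$.

$\beta(H)$ -- the complexity on which the induction runs (Lemma \ref{beta}).

$B$ -- the constant of Lemma \ref{bcl} for the representative in use.

$\lambda$ -- the stretch factor of the train track map in Section \ref{s:tt}.

$c$ -- a bound on the radius of a fork; $c\lambda^k$ bounds cancellation for $f^k$.

$N_0$, $N$ -- the numbers of iterations in Lemmas \ref{forks} and \ref{steady}.

$M$ -- a Lipschitz constant for the representative in Sections \ref{s:cond} and \ref{s:corr}.

$N_1$, $D$ -- the constants of the Overlap Lemma \ref{overlap}.

\end{document}
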